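# On Closed Manifolds with Integrally Pinched Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an $L^{n/2}$ version of the differentiable sphere theorem. For $\delta>1/4$, the Ricci flow deforms a closed manifold to a spherical space form whenever the failure of $\delta$-pinching is small in $L^{n/2}$ compared with the Yamabe constant. We also prove a spectral sphere theorem and an integral gap theorem for harmonic Weyl curvature, both sharp on symmetric spaces. The main tool is an estimate which turns a spectral curvature bound into a pointwise one along the Ricci flow.

## 1. Introduction

Throughout, $(M^n,g)$ is closed and connected, with $n\ge4$. We write $R,W,\mathrm{Rc},E,S$ for its Riemann, Weyl, Ricci, traceless Ricci and scalar curvatures, and put $k=\frac{S}{n(n-1)}$. The extreme sectional curvatures at a point are $K_{\min}$ and $K_{\max}$, and $\lambda(g)$ is the Yamabe constant. We say that $g$ *flows to a space form* if the normalized Ricci flow starting at $g$ converges to a metric of constant positive curvature.

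Huisken [Hu], Margerin [M] and Nishikawa [Ni] proved that this happens when $W$ and $E$ are pointwise small compared with $S>0$. Böhm and Wilking [BW], Brendle and Schoen [BS], and Brendle [B1] went far beyond that range. In particular, strict pointwise $1/4$-pinching suffices.

Much less is known for integral pinching. In dimension four there is the sharp sphere theorem of Chang, Gursky and Yang [CGY]. In general dimensions, Hebey and Vaugon [HV], and at the critical exponent Chen, Wei and Ye [CWY], treat Yamabe metrics for which $W$ and $E$ are small in an integral norm. These are integral counterparts of Huisken's theorem. Our first result is a counterpart of the theorem of Brendle and Schoen.

**Theorem 1.1.** *For $\frac14<\delta<1$ there is $\varepsilon=\varepsilon(n,\delta)>0$ with the following property. If $\lambda(g)>0$ and*
$$\big\|(\delta K_{\max}-K_{\min})_+\big\|_{L^{n/2}}\le\varepsilon\,\lambda(g),$$
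*then $g$ flows to a space form. In particular, $M$ is diffeomorphic to a spherical space form.*

**Remark.** The metric need not be a Yamabe metric, and $S$ may change sign. No further bound on curvature, diameter or volume is assumed. The statement fails for $\delta=\frac14$ because of $\mathbb{CP}^{m}$.

Theorem 1.1 is a case of a more general result. Let $\iota_0$ be the least isotropic curvature, and let $\iota_1\le\iota_0$ be the corresponding quantity for the condition PIC1. Both are normalized to equal $1$ on the unit sphere; see Section 2. The notation $-\gamma\Delta+V\ge0$ means that $\int_M(\gamma|\nabla u|^2+Vu^2)\ge0$ for all $u$.

**Theorem 1.2.** *For $0<\delta<1$ there are $\gamma,\varepsilon>0$, depending only on $n$ and $\delta$, such that $g$ flows to a space form in each of the following cases:*

1. *$g$ is not flat and $-\gamma\Delta+\iota_1-\delta k\ge0$;*
2. *$\lambda(g)>0$ and $\|(\delta k-\iota_1)_+\|_{L^{n/2}}\le\varepsilon\lambda(g)$.*

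**Remark.** A metric with $\iota_1>0$ satisfies these hypotheses for some $\delta$, so the theorem contains the convergence theorem of [B1].

Our constants degenerate as $\delta\to0$, and we do not know whether they must. If $E$ is included in the pinching, we can reach the endpoint, and we can also replace $\iota_1$ by $\iota_0$. We measure the Weyl tensor by
$$\mu=-\iota_0(W),$$
which is comparable to $|W|$, and we put
$$\mathcal D=\mu+\frac{3|E|}{\sqrt{n-2}}.$$

**Theorem 1.3.** *Let $n\ge6$ and suppose that*
$$-\frac{1}{40n^3}\Delta+k-\mathcal D\ge0 .$$
*Then either $g$ flows to a space form, or $g$ is Einstein and locally symmetric.*

**Remark.** Every locally symmetric Einstein space with $S>0$ and $W\ne0$ has $\mathcal D=k$. So the coefficient of $\mu$ is optimal in every dimension; we make no such claim for the other constants. For Einstein metrics, $k-\mathcal D=\iota_0$. Thus for $n\ge6$ the theorem extends the rigidity theorems of Tachibana [Ta] and Brendle [B2] to metrics which satisfy no equation. Integral versions are given in Corollary 4.3.

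When the Weyl tensor is harmonic, one expects an isometric conclusion. Gursky [G] and Gursky and LeBrun [GL] found the optimal $L^2$ gap in dimension four. Tran [Tr] proved an $L^{n/2}$ gap for $|W|$ and $|E|$ in higher dimensions; see also [BCDM], and [LP] for recent pointwise results. In terms of $\mu$ we obtain the optimal constant.

**Theorem 1.4.** *Let $n\ge6$, and let $g$ have harmonic Weyl tensor and $\lambda(g)>0$. Denote by $-\ell$ the least eigenvalue of $E$. If $g$ is not locally conformally flat, then*
$$\|(n-1)\mu+\ell\|_{L^{n/2}}\ge\frac{\lambda(g)}{n}.$$
*Equality holds for every such $g$ which is Einstein and locally symmetric. Conversely, if equality holds and either $n\ge7$ or $g$ is Einstein, then $g$ is locally symmetric.*

Theorems 1.1–1.3 rest on the following estimate.

**Theorem 1.5.** *Let $g(t)$, $0\le t<T$, be a Ricci flow on $M$. Let $\kappa$ be a locally Lipschitz function on $M\times[0,T)$ which satisfies, in the barrier sense,*
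$$(\partial_t-\Delta)\kappa\ge\frac4nS\kappa-K\kappa^2+a|E|^2+bS^2 \tag{1.1}$$
*for constants $K,a,b>0$. Put $\gamma_0=\min\{\frac a{25},\frac1{16nK}\}$. If $-\gamma_0\Delta+\kappa\ge0$ at $t=0$, then the same holds for all $t$, and*
$$\kappa\ge-\frac At\quad\text{on }M\times(0,T),\qquad A=A(n,K,a,b).$$

**Remark.** The constant $\gamma_0$ is independent of $b$, and this is what makes Theorem 1.3 sharp. For earlier estimates on almost nonnegative curvature along the flow, obtained by heat kernel methods on non-collapsed manifolds, see [BCW] and [L].

To prove Theorem 1.5 we follow the lowest eigenvalues of $-\gamma\Delta+\kappa$ for all small $\gamma$ at once. Perelman's formula [P] gives a differential inequality for each of them. Its good term is large whenever the eigenvalues for two nearby values of $\gamma$ differ. We can therefore iterate down to $\gamma=0$, where the eigenvalue becomes $\min\kappa$.

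Section 2 fixes notation and lists the results we quote. Theorem 1.5 is proved in Section 3 and the other theorems in Section 4. The Appendix contains the evolution inequality for $\mathcal D$.

## 2. Preliminaries

### 2.1. Algebraic curvature

We use the conventions of [Tr]. An algebraic curvature tensor $T$ acts on two-forms, and $|T|^2=\frac14\sum T_{ijkl}^2$. Its Ricci contraction is $rc(T)$. The Kulkarni–Nomizu product is written $\circ$, and $I=\frac12g\circ g$. Thus
$$R=W+\frac{E\circ g}{n-2}+kI.$$
For symmetric $h$, put $T(h)_{ik}=\sum T_{ijkl}h_{jl}$.

Let $Q(T)=T^2+T^\sharp$. The trilinear form $\langle Q(T_1,T_2),T_3\rangle$ obtained by polarization is symmetric, and $Q$ maps Weyl tensors to Weyl tensors. For a Weyl tensor $W$,
$$Q(W+cI)=Q(W)+(n-1)c^2I. \tag{2.1}$$

For an orthonormal four-frame $F$ and $\tau\in[0,1]$, set
$$T(F,\tau)=\frac{T_{1313}+\tau^2T_{1414}+T_{2323}+\tau^2T_{2424}-2\tau T_{1234}}{2(1+\tau^2)} .$$
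This is $\langle T\varphi,\bar\varphi\rangle$ for a unit complex two-form $\varphi$. Define
$$\iota_0(T)=\min_FT(F,1),\qquad \iota_1(T)=\min_{F,\tau}T(F,\tau).$$

The mean of $T(F,1)$ over all frames is $k(T)$, so $\iota_1\le\iota_0\le k$. A nonzero Weyl tensor cannot vanish on all frames, so $c(n)|W|\le\mu\le|W|$. If $\iota_1(T)\ge0$, then $rc(T)\ge0$ and $|T|\le C(n)k(T)$.

The cones $\{\iota_j\ge0\}$, $j=0,1$, are invariant under the ODE $T'=Q(T)$ [BS, Ng]. In particular,
$$Q\big(T-\iota_j(T)I\big)(F,\tau)\ge0\quad\text{whenever }(F,\tau)\text{ realizes }\iota_j(T). \tag{2.2}$$

We also need a case of [BW, Theorem 2]. For $s>0$, put $p=s+\frac{n-2}2s^2$ and
$$\Phi(T)=T+s\,rc(T)\circ g+\tfrac{n-2}{n}s^2S(T)I .$$
Then $\Phi^{-1}Q(\Phi T)=Q(T)+D(T)$, where
$$D(T)=p\;rc(T)\circ rc(T)+s^2E(T)^2\circ g+\frac{s^2\big(2-4s-n(n-2)s^2\big)}{n+2n(n-1)p}|E(T)|^2I. \tag{2.3}$$

### 2.2. Ricci flow

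In an evolving orthonormal frame, $(\partial_t-\Delta)R=2Q(R)$.

An inequality $(\partial_t-\Delta)\kappa\ge\psi$ holds in the *barrier sense* if at each point it is satisfied by a smooth local function touching $\kappa$ from above. When $\kappa$ is a minimum of curvature components, such a function is obtained by extending a minimizing frame by radial parallel transport. The maximum principle applies to these inequalities.

We quote the following results.

- **(R1)** [P] If $e^{-f}$ solves the conjugate heat equation, then $\frac d{dt}\int(S+|\nabla f|^2)e^{-f}=2\int|\mathrm{Rc}+\nabla^2f|^2e^{-f}$. If the lowest eigenvalue of $-4\Delta+S$ is positive, the flow becomes singular in finite time.
- **(R2)** [P, Ha] At a finite singular time, suitable rescalings by factors tending to infinity converge to a complete, nonflat ancient solution of bounded curvature. We call it a *singularity model*.
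- **(R3)** [Y], extending [BHS]. A complete ancient solution with $\iota_1\ge\sigma S>0$, for a constant $\sigma>0$, has constant sectional curvature.
- **(R4)** [Hu] If $S>0$ and $|W|+|E|\le c(n)S$, for a suitable $c(n)>0$, then $g$ flows to a space form.

A singularity model of constant positive curvature is compact. In that case (R4) applies to $g(t)$ for some $t$, so $g$ flows to a space form.

### 2.3. The Yamabe constant

With $\gamma_n=\frac4{n(n-2)}$, the definition of $\lambda(g)$ gives
$$\frac{\lambda(g)}{n(n-1)}\|u\|^2_{L^{2n/(n-2)}}\le\int_M\big(\gamma_n|\nabla u|^2+ku^2\big). \tag{2.4}$$

## 3. Spectral Versus Pointwise Bounds

In Sections 3.1 and 3.2, $\kappa$ satisfies (1.1). Let $-x_\gamma(t)$ be the lowest eigenvalue of $-\gamma\Delta+\kappa$ at time $t$. It is continuous in $t$, and
$$\lim_{\gamma\to0}x_\gamma(t)=-\min_M\kappa(\cdot,t). \tag{3.1}$$
We write $D^-x(t)=\limsup_{h\downarrow0}\frac{x(t)-x(t-h)}h$.

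### 3.1. An integral formula

**Lemma 3.1.** *Let $0<\gamma\le\gamma_0$ and $t>0$. Let $e^{-f/2}$ be the first eigenfunction at time $t$, normalized so that $d\nu=e^{-f}d\mathrm{vol}$ is a probability measure. Then, with $B=2K+\frac4{n^2b}$,*
$$D^-x_\gamma\le Bx_\gamma^2-\frac{\gamma}{12n}\Big(\int|\nabla f|^2d\nu\Big)^2 .$$

*Proof.* Put
$$c=4/\gamma,\quad \Lambda=-cx_\gamma(t),\quad G=|\nabla f|^2,\quad H=\nabla^2f.$$
Norms in this proof are taken in $L^2(\nu)$. Since $\kappa$ is Lipschitz, $f\in C^{2,\alpha}$. The eigenvalue equation reads
$$c\kappa=\Lambda+G-2\Delta f. \tag{3.2}$$

Extend $e^{-f}$ to earlier times by the conjugate heat equation. The solution has unit mass, is smooth before time $t$, and is continuous in $C^2$ up to time $t$. The function $\mathcal F=\int(G+c\kappa)\,d\nu$ satisfies $\mathcal F\ge-cx_\gamma$, with equality at time $t$.

For smooth $\phi$ we have $\frac d{dt}\int\phi\,d\nu=\int(\partial_t-\Delta)\phi\,d\nu$. Taking $\phi=S$ and using (R1) gives
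$$\frac d{dt}\int G\,d\nu=\int\big(4\langle\mathrm{Rc},H\rangle+2|H|^2\big)d\nu .$$

Let $\psi$ be the right side of (1.1). For $t'<t$,
$$\int\kappa\,d\nu\,\Big|_{t'}^{t}\ge\int_{t'}^t\!\int\psi\,d\nu .$$
To see this, approximate $\kappa(\cdot,t')$ and $\psi$ from below by smooth functions, solve the heat equation with these as initial value and source, and compare the solution with $\kappa$.

It follows that $-cD^-x_\gamma\ge J$, where, by (3.2),
$$\begin{aligned}J=\int\Big[&2|H|^2+4\langle E,H\rangle+\tfrac4nS(G-\Delta f)+ca|E|^2\\&+\tfrac4nS\Lambda+cbS^2-\tfrac Kc(\Lambda+G-2\Delta f)^2\Big]d\nu .\end{aligned}$$

We estimate $J$ with two integrations by parts. First, integrating $\operatorname{div}(Ge^{-f}\nabla f)$ gives
$$\|G\|^2=\int\langle H,\,Gg+2\,df\otimes df\rangle\,d\nu .$$
Since $|Gg+2\,df\otimes df|^2=(n+8)G^2$ and $n\ge4$, we get
$$\|G\|\le\sqrt{n+8}\,\|H\|\le\sqrt{3n}\,\|H\|,\qquad\|G-2\Delta f\|\le4\sqrt n\,\|H\|. \tag{3.3}$$

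Second, $(G-\Delta f)e^{-f}=\Delta e^{-f}$, and the Bianchi identity gives $\operatorname{div}E=\frac{n-2}{2n}dS$. Hence
$$\frac4n\int S(G-\Delta f)\,d\nu=\frac8{n-2}\int\langle E,\,df\otimes df-H\rangle\,d\nu .$$

The second and third terms of $J$ therefore have a sum bounded in absolute value by
$$\Big(4-\frac8{n-2}+\frac{8\sqrt{n+8}}{n-2}\Big)\|E\|\|H\|\le14\|E\|\|H\|\le\tfrac12\|H\|^2+98\|E\|^2 .$$
The assumption $\gamma\le\gamma_0$ means that $ca\ge100$ and $c\ge64nK$. By (3.3),
$$\frac Kc\|\Lambda+G-2\Delta f\|^2\le\frac{2K}c\Lambda^2+\frac12\|H\|^2 .$$
Finally, $\frac4nS\Lambda+cbS^2\ge-\frac{4\Lambda^2}{n^2bc}$. Altogether,
$$J\ge\|H\|^2-\frac Bc\Lambda^2\ge\frac1{3n}\Big(\int G\,d\nu\Big)^2-\frac Bc\Lambda^2 .$$
Dividing by $-c$ proves the lemma. ∎

### 3.2. The pointwise estimate

*Proof of Theorem 1.5.* We have $D^-x_{\gamma_0}\le Bx_{\gamma_0}^2$ and $x_{\gamma_0}(0)\le0$. By Gronwall's inequality, $x_{\gamma_0}\le0$ for all $t$. This is the first assertion.

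Let $\gamma'<\gamma\le\gamma_0$, and let $e^{-f/2}$ be the eigenfunction for $\gamma'$. Using it as a test function for $\gamma$ gives
$$\frac{\gamma-\gamma'}4\int|\nabla f|^2d\nu\ge x_{\gamma'}-x_\gamma\ge0 .$$
So by Lemma 3.1,
$$D^-x_{\gamma'}\le Bx_{\gamma'}^2-\frac{4\gamma'}{3n}\Big(\frac{x_{\gamma'}-x_\gamma}{\gamma-\gamma'}\Big)^2. \tag{3.4}$$

For $0<q<1$ and $j\ge0$, put $y_j=x_{\gamma_0q^j}$, and define $\eta_j>0$ by
$$\eta_j^2=\tfrac34n(B+2)\gamma_0(1-q)^2q^{j-1}.$$
Fix $q$ so close to $1$ that $\eta_0<1$. Then (3.4) becomes
$$D^-y_{j+1}\le By_{j+1}^2-(B+2)\,\eta_j^{-2}(y_{j+1}-y_j)^2 .$$
Set $A_0=1$ and $A_{j+1}=A_j/(1-\eta_j)$. Since $\sum\eta_j<\infty$, the numbers $A_j$ increase to a finite limit $A$.

We claim that $y_j\le A_j/t$ for all $j$. This holds for $j=0$. Suppose it holds for $j$ and fails for $j+1$. Since $y_{j+1}$ is bounded near $t=0$, there is a first time $t>0$ at which $y_{j+1}=A_{j+1}/t$. At that time
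$$D^-y_{j+1}\ge-A_{j+1}/t^2 .$$
On the other hand $y_{j+1}-y_j\ge\eta_jA_{j+1}/t$, and so
$$D^-y_{j+1}\le-2A_{j+1}^2/t^2 .$$
This is impossible because $A_{j+1}\ge1$, which proves the claim. Letting $j\to\infty$ and using (3.1), we obtain $\kappa\ge-A/t$. ∎

### 3.3. Singularity models

**Proposition 3.2.** *Let $\kappa$ be a continuous $O(n)$-invariant function of the curvature tensor, positively homogeneous of degree one. Suppose that:*

- *$\kappa\le\theta k$ for some $\theta>0$;*
- *$\kappa(R)=k(R)=0$ only for $R=0$;*
- *$\kappa$ satisfies (1.1) along the Ricci flow starting at $g$.*

*Assume that $g$ is not flat and that $-\gamma\Delta+\kappa\ge0$, where $\gamma\le\gamma_0$ and $\gamma<\frac{4\theta}{n(n-1)}$. Then the flow has a finite singular time $T$, and $\kappa$ is bounded below on $M\times[0,T)$. In particular $\kappa\ge0$ on every singularity model.*

*Proof.* The assumptions give $-\gamma'\Delta+S\ge0$ for some $\gamma'<4$. If the lowest eigenvalue of $-4\Delta+S$ were not positive, its eigenfunction would therefore be constant, and $S\equiv0$. Then $\kappa\le0$ and $\int\kappa\ge0$, so $\kappa\equiv0$ and $g$ would be flat.

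Hence $T<\infty$ by (R1). Theorem 1.5 bounds $\kappa$ from below, and this lower bound tends to zero under the rescalings in (R2). ∎

## 4. Rigidity Theorems

### 4.1. Estimates

We need two algebraic inequalities. The first is classical when $-\mu$ is replaced by the least eigenvalue of $W$ [Ta]. Our proof uses the invariance of $\{\iota_0\ge0\}$, as Brendle's maximum principle argument [B2] does.

**Lemma 4.1.** *Every Weyl tensor satisfies $\langle Q(W),W\rangle\le(n-1)\mu|W|^2$.*

*Proof.* We may assume $\mu=1$. Let $W(t)$ solve $W'=Q(W)$ with $W(0)=W$. By (2.1), the tensor $W(t)+(1-(n-1)t)^{-1}I$ solves the same ODE, and it starts in $\{\iota_0\ge0\}$. Hence
$$\mu(W(t))\le(1-(n-1)t)^{-1},$$
so $W(t)$ exists on $[0,\frac1{n-1})$.

Put $\vartheta=\langle Q(W),W\rangle/|W|^2$. By the symmetry of the trilinear form and the Cauchy–Schwarz inequality,
$$\vartheta'=3\frac{|Q(W)|^2}{|W|^2}-2\vartheta^2\ge\vartheta^2 .$$
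If $\vartheta(0)>n-1$, then $\vartheta$ would blow up before time $\frac1{n-1}$. ∎

**Lemma 4.2.** *If $n\ge6$ and $h$ is symmetric and traceless, then $\langle W(h),h\rangle\le n\mu|h|^2$.*

*Proof.* The tensor $T=W+\mu I$ has $\iota_0(T)=0$ and $rc(T)=\rho g$, where $\rho=(n-1)\mu$. On traceless tensors, $T(h)=W(h)-\mu h$. So it suffices to exclude $T(h)=\beta h$ with $\beta>\rho$ and $h\neq0$ traceless.

Diagonalize such an $h$, with eigenvalues $h_1\le\dots\le h_n$. Put
$$K_{ij}=T_{ijij},\qquad m=\tfrac12(h_1+h_2)<0,\qquad m'=\tfrac12(h_{n-1}+h_n)>0 .$$
Then $\sum_jK_{ij}=\rho$ and $\sum_jK_{ij}h_j=\beta h_i$. With $u_j=K_{1j}+K_{2j}$, these relations give
$$\sum_{j\ge3}u_j(h_j-m)=2m(\beta-\rho)<0 .$$

The frames $(e_1,e_2,e_i,\pm e_j)$ show that $u_i+u_j\ge0$ for distinct $i,j\ge3$. So the sum can be negative only if the largest of the nonnegative weights $h_j-m$ exceeds the sum of the others. The same reasoning applies to $-h$. Thus
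$$h_n-m>\sum_{j=3}^{n-1}(h_j-m),\qquad m'-h_1>\sum_{j=2}^{n-2}(m'-h_j).$$
Adding these inequalities gives
$$h_n-h_1>(n-4)(m'-m)\ge2(m'-m)\ge h_n-h_1,$$
a contradiction. ∎

### 4.2. Uniform pinching

*Proof of Theorem 1.2(1).* The cone $\mathcal K=\{\iota_1\ge\delta k\}$ is closed, and $\iota_1>0$ on $\mathcal K\setminus\{0\}$. Since $\Phi\to\mathrm{id}$ as $s\to0$, we can fix $s=s(n,\delta)>0$ such that $2-4s-n(n-2)s^2>0$ and
$$\kappa(R):=\iota_1(\Phi^{-1}R)\ge0\quad\text{for }R\in\mathcal K .$$

Put $\theta=(1+2(n-1)p)^{-1}$. Then $\kappa\le\theta k$ and $\kappa(R+cI)=\kappa(R)+\theta c$. Also, $\kappa=k=0$ forces $R=0$. For every $R$, the tensor $R-\frac{\iota_1-\delta k}{1-\delta}I$ lies in $\mathcal K$. Hence
$$\kappa\ge\frac{\theta}{1-\delta}(\iota_1-\delta k). \tag{4.1}$$

Next we verify (1.1). The tensor $T=\Phi^{-1}R$ satisfies $(\partial_t-\Delta)T=2Q(T)+2D(T)$. Let $(F,\tau)$ realize $\iota_1(T)$ and put $T_0=T-\kappa I$.

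By (2.2), $Q(T_0)(F,\tau)\ge0$. By (2.3), $D$ is positive definite at every nonzero point of $\{\iota_1\ge0\}$, because the Ricci tensor there is nonnegative and nonzero. By homogeneity, $D(T_0)(F,\tau)\ge c|T_0|^2$. Since $Q$ and $D$ are quadratic,
$$(\partial_t-\Delta)\kappa\ge2c|T_0|^2-C|\kappa|\big(|T_0|+|\kappa|\big)\ge c'|R|^2-C'\kappa^2 .$$
This implies (1.1), with $K,a,b$ depending only on $n$ and $\delta$.

If $\gamma=\gamma(n,\delta)$ is small enough, (4.1) shows that Proposition 3.2 applies. On a singularity model we therefore have $R=\Phi(T)$ with $\iota_1(T)\ge0$. Since $rc(T)\ge0$, the definition of $\Phi$ gives
$$\iota_1(R)\ge\tfrac{n-2}ns^2\theta\,S .$$
The model is not flat, so $S>0$ by the strong maximum principle. By (R3) it has constant curvature. Hence $g$ flows to a space form. ∎

*Proof of Theorem 1.2(2).* Let $\gamma$ be the constant of part (1) for $\delta/2$. Put
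$$\sigma=\min\{\delta/2,(1-\delta)\gamma\},\qquad \varepsilon=\frac{\sigma}{n(n-1)},\qquad\omega=(\delta k-\iota_1)_+ .$$
The quantity $\frac{\iota_1-rk}{1-r}=k-\frac{k-\iota_1}{1-r}$ is nonincreasing in $r\in(0,1)$. Comparing $r=\delta/2$ with $r=\delta-\sigma$ gives
$$\iota_1-\tfrac\delta2k\ge m(\sigma k-\omega),\qquad m=\frac{1-\delta/2}{1-\delta+\sigma}.$$
We have $m\sigma\gamma_n\le\gamma$. So by (2.4) and Hölder's inequality,
$$\int\Big(\gamma|\nabla u|^2+\big(\iota_1-\tfrac\delta2k\big)u^2\Big)\ge m\big(\varepsilon\lambda(g)-\|\omega\|_{L^{n/2}}\big)\|u\|^2_{L^{2n/(n-2)}}\ge0 .$$
Since $\lambda(g)>0$, the metric is not flat, and part (1) applies. ∎

*Proof of Theorem 1.1.* Berger's inequality $|R_{1234}|\le\frac23(K_{\max}-K_{\min})$ gives $\iota_1\ge\frac13(4K_{\min}-K_{\max})$. Put $\delta'=\frac{4\delta-1}3\in(0,1)$. Since $k\le K_{\max}$,
$$\delta'k-\iota_1\le\tfrac43(\delta K_{\max}-K_{\min}).$$
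Now apply Theorem 1.2(2) with $\delta'$. ∎

### 4.3. Borderline pinching

Let $n\ge6$, and put $\kappa_\theta=\theta k-\mathcal D$ for $0<\theta\le1$. The Appendix shows that
$$(\partial_t-\Delta)\kappa_\theta\ge\frac4nS\kappa_\theta-K_\theta\kappa_\theta^2+\frac{9|E|^2}{2(n-2)}+\theta(1-\theta)k^2, \tag{4.2}$$
where
$$K_\theta=2n^2-6n+6+9n^2\,\frac{1-\theta}\theta .$$
For $\theta<1$ close to $1$, this is (1.1) with $K=2n^2$. The corresponding constant is $\gamma_0=\frac1{32n^3}$.

*Proof of Theorem 1.3.* The lowest eigenvalue of $-\gamma_0\Delta+\kappa_1$ is nonnegative by hypothesis. We distinguish two cases.

**Case 1: the eigenvalue is positive.** Then $-\gamma_0\Delta+\kappa_{\theta_0}\ge0$ for some $\theta_0<1$ close to $1$. By Proposition 3.2, the singular time $T$ is finite and $\kappa_{\theta_0}$ is bounded below.

We claim that $\kappa_{\theta_1}$ is bounded below for every $\theta_1\in(0,\theta_0)$. By (4.2), there are $c,C>0$ such that
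$$(\partial_t-\Delta)\kappa_\theta\ge ck^2-C\kappa_\theta^2\quad\text{for all }\theta\in[\theta_1,\theta_0].$$
Suppose that $\kappa_\theta\ge-A$ with $A>0$. Let $\eta>0$ satisfy $\theta-\eta\ge\theta_1$ and $\eta^2<c/(4C)$. At a point where $\kappa_{\theta-\eta}=-y<-2A$, we have
$$\eta k=\kappa_\theta-\kappa_{\theta-\eta}\ge y/2,$$
and so $ck^2-Cy^2>0$. By the maximum principle, $\kappa_{\theta-\eta}$ is bounded below. Finitely many such steps prove the claim.

A singularity model therefore satisfies $\mathcal D\le\theta_1k$ for all small $\theta_1>0$. So $W=E=0$ on it, and by Schur's lemma it has constant positive curvature. Hence $g$ flows to a space form.

**Case 2: the eigenvalue is zero.** Since $\frac1{40n^3}<\gamma_0$, the hypothesis forces the eigenfunction to be constant. Thus $\kappa_1\equiv0$ initially. By (4.2) and the maximum principle, $\kappa_1\ge0$ along the flow.

If $\kappa_1\not\equiv0$ at some time, Case 1 applies from that time on. Otherwise (4.2) gives $E\equiv0$. Then $g$ is Einstein with $\iota_0=k-\mu=0$. Closed Einstein manifolds with $\iota_0\ge0$ are locally symmetric [B2]. ∎

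**Corollary 4.3.** *Let $n\ge6$, $\lambda(g)>0$ and $\sigma=\frac{n-2}{160n^2}$. The conclusion of Theorem 1.3 holds in each of the following cases:*

1. *$\|(\mathcal D-(1-\sigma)k)_+\|_{L^{n/2}}\le\dfrac{\sigma\lambda(g)}{n(n-1)}$;*
2. *$g$ is a Yamabe minimizer of unit volume, and $\|\mathcal D\|_{L^p}\le\dfrac{\lambda(g)}{n(n-1)}$ for some $p\ge120n^2$.*

*Proof.* Note that $\sigma\gamma_n=\frac1{40n^3}$. In case (1), the hypothesis of Theorem 1.3 follows from (2.4) and Hölder's inequality.

In case (2) we have $k=\frac{\lambda(g)}{n(n-1)}$ and $r:=\frac n{2p}\le\sigma$. By the inequalities of Hölder and Young, and by (2.4),
$$\int\mathcal Du^2\le k\|u\|_{L^{2n/(n-2)}}^{2r}\|u\|_{L^2}^{2-2r}\le\int\big(r\gamma_n|\nabla u|^2+ku^2\big).$$
So Theorem 1.3 applies again. ∎

### 4.4. Harmonic Weyl curvature

Suppose that $W$ is divergence-free. The Bochner formula of [Tr] states that
$$\Delta|W|^2=2|\nabla W|^2-4\langle Q(W),W\rangle+2\langle\mathrm{Rc}\circ g,W^2\rangle .$$
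The eigenvalues of $\mathrm{Rc}\circ g$ are at least $2(S/n-\ell)$. So Lemma 4.1 gives
$$\tfrac12\Delta|W|^2\ge|\nabla W|^2+2(n-1)V|W|^2,\qquad V=k-\mu-\frac\ell{n-1}. \tag{4.3}$$

We can now justify the sharpness statements. Let $g$ be Einstein and locally symmetric, with $S>0$ and $W\ne0$. Its curvature operator is nonnegative, so $\mu\le k$, while (4.3) gives $\mu\ge k$. Hence $\mathcal D=\mu=k$. By Obata's theorem [O], $g$ is a Yamabe minimizer. So equality holds in Theorem 1.4 and, after scaling to unit volume, in both parts of Corollary 4.3.

*Proof of Theorem 1.4.* As in [GL], we use the refined Kato inequality, which here reads $|\nabla W|^2\ge\frac{n+1}{n-1}|\nabla|W||^2$ [Br, CGH].

Put $\alpha=\frac{n-3}{n-1}$ and $w=(|W|^2+\epsilon)^{1/2}$ for $\epsilon>0$. Since $|\nabla w|\le|\nabla|W||$, (4.3) gives
$$w\Delta w\ge(1-\alpha)|\nabla w|^2+2(n-1)V|W|^2 .$$
Equivalently,
$$\Delta w^\alpha\ge2(n-3)V|W|^2w^{\alpha-2}.$$
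Multiply by $w^\alpha$, integrate, and let $\epsilon\to0$. We find that $v=|W|^\alpha$ lies in $H^1$ and satisfies
$$\int\Big(\frac{|\nabla v|^2}{2(n-3)}+Vv^2\Big)\le0 .$$
Combining this with (2.4) and Hölder's inequality,
$$\begin{aligned}\frac{\lambda(g)}{n(n-1)}\|v\|^2_{L^{2n/(n-2)}}+\frac{(n-4)(n-6)}{2n(n-2)(n-3)}\int|\nabla v|^2&\le\int\Big(\mu+\frac\ell{n-1}\Big)v^2\\&\le\Big\|\mu+\frac\ell{n-1}\Big\|_{L^{n/2}}\|v\|^2_{L^{2n/(n-2)}} .\end{aligned}$$
Since $v\not\equiv0$ and $n\ge6$, the inequality of the theorem follows.

Suppose that equality holds. Then $v$ gives equality in (2.4) and in Hölder's inequality. Moreover $v$ is constant: by the gradient term if $n\ge7$, and by Obata's uniqueness theorem [O] if $g$ is Einstein.

The two equalities now show that $k$ and $\mu+\frac\ell{n-1}$ are constant and equal. So $V\equiv0$, and (4.3) gives $\nabla W=0$. A Riemannian metric with parallel nonzero Weyl tensor is locally symmetric [DR]. ∎

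## 5. Appendix

Here we prove (4.2). Let $n\ge6$ and $e=3|E|/\sqrt{n-2}$, so that $\mathcal D=\mu+e$. All differential inequalities hold in the barrier sense.

**The Weyl tensor.** Write $R=W+P\circ g$, and let $p_i$ be the eigenvalues of $P$. The mixed term $Q(W,P\circ g)$ has no Weyl part, by the symmetry of the trilinear form.

The tensor $Q(P\circ g)$ is diagonal, with entries
$$(p_i+p_j)^2+\sum_{l\ne i,j}(p_i+p_l)(p_j+p_l).$$
These equal $(n-2)p_ip_j$ up to terms of the form $c_i+c_j$, which have no Weyl part. Hence
$$(\partial_t-\Delta)W=2Q(W)+\tfrac1{n-2}(E\circ E)_{\mathrm{Weyl}} .$$

We have $|E\circ E|\le\sqrt2|E|^2$. At a frame realizing $\iota_0(W)$, (2.1) and (2.2) give $Q(W)(F,1)\ge-(n-1)\mu^2$. Therefore
$$(\partial_t-\Delta)\mu\le2(n-1)\mu^2+\tfrac{\sqrt2}9e^2 . \tag{5.1}$$

**The Ricci tensor.** We have $(\partial_t-\Delta)\mathrm{Rc}=2R(\mathrm{Rc})$. Taking the trace gives $(\partial_t-\Delta)k\ge2(n-1)k^2$. In a basis diagonalizing $E$ one finds
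$$\langle R(\mathrm{Rc}),E\rangle=\langle W(E),E\rangle+(n-2)k|E|^2-\tfrac2{n-2}\operatorname{tr}E^3 .$$
By Lemma 4.2, and since $|\operatorname{tr}E^3|\le|E|^3$ and $n\ge6$,
$$(\partial_t-\Delta)e\le2n\mu e+2(n-2)ke+\tfrac23e^2 . \tag{5.2}$$
At points where $E=0$, the zero function serves as a barrier.

**The sum.** Since $\frac{\sqrt2}9+\frac23<1$, adding (5.1) and (5.2) gives
$$(\partial_t-\Delta)\mathcal D\le2(n-1)\mathcal D^2+2(n-2)(k-\mathcal D)e-e^2 .$$
Substitute $\mathcal D=\theta k-\kappa$, where $\kappa=\kappa_\theta$. Then
$$\begin{aligned}(\partial_t-\Delta)\kappa\ge{}&\tfrac4nS\kappa-2(n-1)\kappa^2+e^2-2(n-2)\kappa e\\&+(1-\theta)\big[2(n-1)\theta k^2-4(n-1)k\kappa-2(n-2)ke\big].\end{aligned}$$

From $0\le e\le\mathcal D\le\theta|k|+|\kappa|$ we get $ke\le\theta k^2+|k\kappa|$. So the bracket is at least
$$2\theta k^2-6n|k\kappa|\ge\theta k^2-\frac{9n^2}\theta\kappa^2 .$$
Finally, $e^2-2(n-2)\kappa e\ge\frac12e^2-2(n-2)^2\kappa^2$. These estimates give (4.2). ∎
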